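# Subquadratic Cell-Probe Data Structures for (min,+) Products and Dynamic Shortest Paths

Claude

*Autonomous unpublished manuscript*

## Abstract

The Online Matrix-Vector (OMv) conjecture is false in the cell-probe model: a preprocessed Boolean $n\times n$ matrix can be multiplied by a vector with $\tilde O(n^{3/2})$ probes [Larsen, Williams, SODA 2017; Chakraborty, Kamma, Larsen, STOC 2018]. The known data structures rely on the entries being bits. We give a general data structure that does not. Suppose that the queries to an array of $m$ numbers can be answered by comparing entries with constants, using decision trees with $\Lambda$ leaves in total. Then for every $k$, after storing $k\lceil\log\Lambda\rceil$ extra bits, each query can be answered deterministically by reading $O(m/k)$ entries. The extra bits name a *stable committee* of leaves, in an election whose voters are the entries. We use this to answer two questions, and add a matching lower bound.

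**Do weights make OMv quadratic?** They do not. Online $(\min,+)$ matrix-vector multiplication takes $O(n^{3/2})$ probes, for arbitrary integer weights that fit in a word. Exact optimal transport with a preprocessed cost matrix takes $\tilde O(n^{3/2})$ probes for polynomially bounded integers.

**Can exact dynamic graph problems have quadratic cell-probe lower bounds?** Several central ones cannot. Under vertex updates, we obtain $O(n^{3/2})$ amortized probes per operation for shortest paths in weighted digraphs and for maximum matching in general graphs. We also obtain $O(n^{5/3})$ in the worst case.

**Is $3/2$ the right exponent?** For our static problems and systematic data structures, it is. Even the one-bit Boolean query $u^{\top}Mv$ needs $t\cdot r\ge n^{3-o(1)}$, where $r$ is the number of extra bits and $t$ is the number of entries read. This closes a polynomial gap left by Chakraborty, Kamma and Larsen.

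# Part I. Extended Abstract

## 1 Introduction

In an *online matrix-vector problem*, we preprocess an $n\times n$ matrix $M$ and then receive vectors $v$ one at a time. Each product must be reported before the next vector arrives. The trivial algorithm reads all $n^2$ entries for every vector. The OMv conjecture [HKNS15] says that, over the Boolean semiring, no algorithm in the word RAM model saves a polynomial factor. It implies tight lower bounds for many dynamic problems.

Unconditional lower bounds for data structures are usually proved in the *cell-probe model* [Yao81], which charges only for memory accesses. It is therefore natural to ask: *which of these conditional lower bounds can be proved in that model?*

**Example: The family of online products.** (i) For the Boolean product, Larsen and Williams [LW17] gave a deterministic structure with $O(n^{7/4})$ probes per query. Chakraborty, Kamma and Larsen [CKL18] improved this to $\tilde O(n^{3/2})$ with randomization. (ii) Hu and Polak [HP24] reduced the equality, dominance, min-witness, min-max and bounded monotone $(\min,+)$ products to the Boolean one. Hence these also take $O(n^{2-\epsilon})$ probes per query for some $\epsilon>0$. (iii) The general $(\min,+)$ product,
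$$(M\otimes v)_i=\min_j\,(M_{ij}+v_j),$$
is not covered by these reductions. Its hardness has been used as an assumption in its own right [CDG+18]. To our knowledge, no $O(n^{2-\epsilon})$ bound was known for it, even with free computation and polynomially bounded weights.

The obstacle in (iii) is easy to describe. The Boolean structures store a few large submatrices that are all zero, or nearly so. An entry covered by one of them is known and never has to be read again. A stored $(\min,+)$ product gives only an *inequality* for each entry, and the next query may need a slightly stronger one.

**Our Main Contributions.** We show that the cell-probe complexity of a problem is bounded in terms of the *size* of its decision trees, however deep they are. This has the following consequences.

**(I) Weighted products.** The $(\min,+)$ product takes $O(n^{3/2})$ probes, deterministically and in the worst case. So the $(\min,+)$ version of the OMv conjecture is false in the cell-probe model. Boolean matrices are a special case, so we also derandomize the bound of [CKL18].

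**(II) Dynamic graphs.** A *vertex update* changes all edges at one vertex. Two vertex updates and one distance query compute $u^\top Mv$. Thus the OMv conjecture predicts $n^{2-o(1)}$ time per operation for dynamic shortest paths. We achieve $O(n^{3/2})$ amortized probes with arbitrary nonnegative integer weights. We obtain similar bounds for exact matching problems.

**(III) Tightness.** A data structure is *systematic* if it keeps its input unchanged and adds $r$ bits of *redundancy*. For the $n$-bit query $Mv$, such a structure must read $\Omega(n^3/r)$ entries [CKL18]. For the one-bit Boolean query $u^\top Mv$, the bounds of [CKL18] at $r=n^{3/2}$ left the answer between $n/\log n$ and $\tilde O(n^{3/2})$. We prove that it is $n^{3/2\pm o(1)}$, and determine the whole trade-off up to a factor $n^{o(1)}$.

**Remark.** Our data structures use unbounded computation. They rule out cell-probe lower bounds, but they do not give fast word RAM algorithms. Our lower bound concerns systematic structures only.

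**Paper Organization.** Section 2 states the results. Sections 3 and 4 discuss related work and open problems, and Section 5 outlines the main proof. Part II constructs the general data structure, Part III applies it, and Part IV proves the lower bound.

## 2 Our Contributions in Details

### 2.1 From Decision Trees to Data Structures

The data is an array $x$ of $m$ entries from a finite ordered set. A *threshold forest* has one decision tree for each possible query. Every inner node asks "is $x_e\le\theta$?" for some position $e$ and constant $\theta$. The *size* of the forest is the total number of leaves in all its trees.

**Theorem 2.1 (Main).** *Consider a threshold forest of size $\Lambda\ge2$ on $m$ entries, and let $\lambda=\lceil\log_2\Lambda\rceil$. For every integer $k\ge1$, there is a deterministic systematic data structure with $k\lambda$ bits of redundancy that evaluates any tree of the forest by reading at most $48m/k$ entries.*

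The theorem is easiest to apply through *searches*. A search runs through a list of threshold tests and stops at the first one that holds. For example, finding the cheapest edge leaving a vertex set is one search. A search may inspect every entry, but it has few possible outcomes. We will see that an algorithm making $K$ adaptive searches, on a query of at most $K$ words, can be simulated with $O(\sqrt{mK})$ probes in total.

### 2.2 Static Problems

Below, weights are integers in $\{0,\dots,W\}$ and a word has $w=\Theta(\log(nW))$ bits. In the first two rows of the table, the weight $\infty$ is also allowed.

| Data ($n\times n$ matrix) | Query | Answer | $K$ |
|---|---|---|---|
| Matrix $M$ | Vector $v$ | $M\otimes v$ | $O(n)$ |
| Weighted digraph | Vertex set $A$, source in $A$ | Shortest-path tree and distances in the subgraph induced by $A$ | $O(n)$ |
| Cost matrix | Integer supplies and demands of total $\mathrm{poly}(nW)$ | Optimal transport plan | $O(n\log(nW))$ |
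| Weighted bipartite graph | Vertex set $A$ | Maximum-weight matching in the subgraph induced by $A$ | $O(n\log(nW))$ |

**Theorem 2.2.** *For every problem in the table and every $k\ge1$, there is a deterministic systematic data structure with $O(kK)$ words of redundancy that reads $O(n^2/k)$ entries per query. In particular, $O(n\sqrt K)$ words of redundancy and $O(n\sqrt K)$ probes per query suffice.*

### 2.3 Dynamic Problems

**Theorem 2.3.** *The following problems have deterministic cell-probe data structures under vertex updates, with $O(n^2)$ words of space and $O(n^2)$ probes for preprocessing.*

1. *Single-source shortest-path queries, from any source, in a weighted digraph. Updates take $O(n^{3/2})$ amortized probes and queries take $O(n^{3/2})$ probes. Alternatively, both take $O(n^{5/3})$ probes in the worst case.*
2. *Maintaining a maximum matching in a general graph. Updates take $O(n^{3/2})$ amortized probes, or $O(n^{5/3})$ in the worst case.*
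3. *Maintaining a maximum-weight matching in a bipartite graph. Updates take $O(n^{3/2}\log^{1/2}(nW))$ amortized probes, or $O(n^{5/3}\log^{1/3}(nW))$ in the worst case.*

### 2.4 A Matching Lower Bound

**Theorem 2.4.** *There is a constant $C$ such that the following holds for all large $n$ and all $r$ with $n\le r\le n^2/2^{C\sqrt{\log n}}$. Consider a randomized systematic data structure with $r$ bits of redundancy for an $n\times n$ Boolean matrix $M$. Suppose that it answers each Boolean query $u^\top Mv$ with error probability at most $1/3$ and reads at most $t$ entries. Then*
$$t\ \ge\ \frac{n^3}{r\cdot2^{C\sqrt{\log n}}}.$$

Theorem 2.2 gives $t=O(n^3\log n/r)$ for Boolean matrices, so this is tight up to a factor $2^{O(\sqrt{\log n})}$. The lower bound carries over to all four problems in the table (Corollary 10.4).

## 3 Related Work

The closest earlier results are [LW17] and [CKL18]. The plan of storing a few certificates, and reading only what they leave undecided, is due to Larsen and Williams. Both papers choose the certificates greedily. We replace the greedy choice, and we allow any leaf of any decision tree as a certificate. Stored lower bounds also prune shortest-path searches in the landmark method of Goldberg and Harrelson [GH05]. Keeping a very large family of root-to-leaf paths inside the non-uniform program, rather than in memory, is a device used in [BNS20].

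The replacement for the greedy choice comes from social choice theory. Cheng, Jiang, Munagala and Wang [CJMW19] proved that stable *lotteries* over committees exist. Jiang, Munagala and Wang [JMW20] rounded them to approximately stable committees, and better constants appear in [CLR+25]. Lemma 7.1 is their result. We have not seen it used for data structures before.

Our algorithm for optimal transport adapts the cutting-plane method that Blikstad et al. [BBE+22] used for the communication and query complexity of bipartite matching. The expression $\sqrt{mK}$ also appears in quantum query complexity [DHHM06, LL16], where the saving comes from quantum search rather than preprocessing.

In the word RAM model, all-pairs distances can be maintained under vertex updates in $\tilde O(n^2)$ amortized time [DI04] and $\tilde O(n^{2.5})$ worst-case time [Mao24]. Those algorithms answer distance queries in constant time, whereas our queries cost as much as our updates. The recent truly subcubic algorithm for all-pairs shortest paths [AV26] multiplies two matrices that are both known in advance.

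Lower bounds for systematic structures on $m$ bits typically have the form $t\cdot r=\Omega(m)$ for one-bit queries [GM07, GHL+26]. Chakraborty et al. [CKL18] went beyond this for $u^\top Mv$ over $\mathbb F_2$. Theorem 2.4 does so over the Boolean semiring. Its hard matrices are supported on a blow-up of the Ruzsa–Szemerédi graph [RS78].

## 4 Future Directions

1. *Worst-case updates.* Can $n^{5/3}$ be lowered to $n^{3/2}$ in Theorem 2.3? We do not know how to compute one committee for the whole matrix in small steps.
2. *More space.* Can $O(n^{3/2-\epsilon})$ probes be achieved with polynomial space? This is open even for Boolean $u^\top Mv$.
3. *Sparse graphs.* Our bounds depend on the number of vertex pairs. They save nothing on graphs with fewer than $n^{3/2}$ edges.

## 5 An Overview of the Proof of Theorem 2.1

The inputs that reach a given leaf form a *box*, that is, a product of intervals, one for each entry. Naming a leaf that $x$ reaches costs only $\lambda$ bits, and it gives an interval for every entry of $x$.

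**The high-level strategy.** We store $k$ leaves reached by $x$ and intersect their intervals. A query walks down its own tree and reads an entry only if the known interval does not decide the current test. Whenever this happens, the leaf of the query has a sharper bound on that entry than every stored leaf. So we want $k$ leaves that no other leaf reached by $x$ improves in many positions.

**Why a greedy choice fails.** For bits, we can keep adding any leaf that improves more than $m/k$ positions. Each position improves at most once, so we stop within $k$ steps. A number in $\{0,\dots,W\}$ can improve $W$ times, and then this argument gives nothing.

**Entries as voters.** Give each entry two votes. One ranks the leaves by their lower bound on the entry, and the other by their upper bound. We need a committee of $k$ candidates such that no candidate is preferred to the entire committee by more than an $O(1/k)$ fraction of the voters. Such a committee exists in every election. The number of distinct values then plays no role.

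# Part II. The General Data Structure

## 6 The Models

**Cell probes.** The memory consists of cells of $w$ bits. An operation receives its input for free, and pays one probe for each cell that it reads or writes. All other computation is free, and the program may depend arbitrarily on the problem and its size. Only the memory persists between operations.

**Systematic structures.** The data is $x\in D^E$. Here $E$ is a set of $m$ *positions* and $D$ is a finite totally ordered set. We assume that $w\ge\max\{2,\log_2(m|D|)\}$ and that a cell can hold an address. A systematic structure stores $x$ with one entry per cell, together with $r$ bits of redundancy. A query that reads all the redundancy and $t$ entries makes $t+\lceil r/w\rceil$ probes.

**Definition 6.1 (Threshold forest).** A *threshold forest* consists of a finite binary tree $T_q$ for each query $q$ in a finite set. Each inner node is labelled with a test $x_e\le\theta$, and each leaf with an answer. To *evaluate* $T_q$ on $x$ is to output the label of the leaf that $x$ reaches.

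A *box* is a set $B=\prod_{e}B_e$, where each $B_e$ is a nonempty interval of $D$. We discard leaves that no input reaches. The inputs that reach any other leaf $\ell$ form a box $B^\ell$. The forest is part of the program, so the index of $\ell$ determines $B^\ell$ without any probes.

**Definition 6.2 (Search).** A *search* is given by a list of distinct tests, each of the form $x_e\le\theta$ or $x_e>\theta$. It returns the first test that holds, or reports that none does. A *$K$-search algorithm* is a deterministic algorithm that receives a query of at most $K$ words and accesses $x$ only through at most $K$ adaptively chosen searches.

**Fact 6.3.** *A $K$-search algorithm defines a threshold forest of size at most $2^{3Kw}$.*

*Proof.* A search is a path of threshold tests with at most $2m|D|+1\le2^{2w}$ exits. So each tree has at most $2^{2Kw}$ leaves. Padding queries to $K$ words, there are at most $2^{Kw}$ trees. ∎

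**Fact 6.4.** *One search reads an entry. Given $F\subseteq E$ and numbers $(g_e)_{e\in F}$, one search also finds a position $e\in F$ minimizing $x_e+g_e$, together with $x_e$, or reports that all entries in $F$ are $\infty$.*

*Proof.* For the second statement, list the tests $x_e\le\theta$, for $e\in F$ and finite $\theta\in D$, in nondecreasing order of $\theta+g_e$. Let $\mu$ be the minimum, and suppose it is finite. Every test that holds has $\theta+g_e\ge x_e+g_e\ge\mu$, and some test that holds has $\theta+g_e=\mu$. So the first one has $\theta=x_e$ and $x_e+g_e=\mu$. The first statement is the case $|F|=1$. ∎

## 7 Stable Committees

Consider $N$ voters and a finite nonempty set $\mathcal C$ of candidates. Each voter $v$ gives each candidate $c$ a real score $s_v(c)$. A *committee* is a set $S\subseteq\mathcal C$. Put $s_v(S)=\max_{c\in S}s_v(c)$, with $s_v(\emptyset)=-\infty$. We say that $v$ *defects from $S$ to $c$* if $s_v(c)>s_v(S)$.

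**Lemma 7.1 ([JMW20], with a weaker constant).** *For every integer $k\ge1$, there is a committee $S$ with $|S|\le k$ such that, for every candidate $c$, at most $24N/k$ voters defect from $S$ to $c$.*

For completeness we give the proof, following [CJMW19, JMW20]. The first step serves half of the voters.

**Claim 7.2.** *Let $V$ be a set of voters and let $j\ge0$ be an integer. There are a committee $S$ with $|S|\le j$ and a set $V'\subseteq V$ with $|V'|\ge|V|/2$ such that, for every $c$, at most $2|V|/(j+1)$ voters of $V'$ defect from $S$ to $c$.*

*Proof.* Consider a zero-sum game in which one player picks a committee $T$ of size at most $j$, and the other picks a candidate $c$. The first player pays the number of voters of $V$ who defect from $T$ to $c$.

Suppose that $c$ is drawn from a distribution $\mu$. The first player can form $T$ from $j$ independent samples of $\mu$. A voter then defects only if $c$ is the unique best among $j+1$ independent samples. This has probability at most $1/(j+1)$. By the minimax theorem, there is a distribution $\Delta$ on committees of size at most $j$ such that
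$$\sum_{v\in V}\ \Pr_{T\sim\Delta}\big[s_v(c)>s_v(T)\big]\le\frac{|V|}{j+1}\qquad\text{for every }c.\tag{1}$$

Let $\theta_v$ be a median of $s_v(T)$ under $\Delta$. Thus both $s_v(T)\ge\theta_v$ and $s_v(T)\le\theta_v$ have probability at least $1/2$. By averaging, some $S$ in the support of $\Delta$ has $s_v(S)\ge\theta_v$ for at least half of the voters of $V$. Let $V'$ consist of these voters.

If $v\in V'$ defects from $S$ to $c$, then $s_v(c)>\theta_v$. So $v$ contributes at least $1/2$ to the sum in (1). The claim follows. ∎

*Proof of Lemma 7.1.* Let $V_0$ be the set of all voters. For $i=0,1,\dots$, apply Claim 7.2 to $V_i$ with $j_i=\lfloor(k/3)(2/3)^i\rfloor$. This gives $S_i$ and $V_i'$, and we set $V_{i+1}=V_i\setminus V_i'$. Since $|V_i|\le N/2^i$, eventually no voter remains.

Let $S=\bigcup_iS_i$. Then $|S|\le\sum_ij_i\le k$. A voter of $V_i'$ who defects from $S$ to $c$ also defects from $S_i$ to $c$. Hence the number of voters who defect from $S$ to $c$ is at most
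$$\sum_{i\ge0}\frac{2N/2^i}{(k/3)(2/3)^i}=\frac{6N}{k}\sum_{i\ge0}\Big(\frac34\Big)^i=\frac{24N}{k}.\qquad∎$$

We use the lemma in the following form.

**Lemma 7.3.** *Let $\mathcal B$ be a nonempty family of boxes over a set $\Gamma$ of positions, and let $k\ge1$. There are $B^1,\dots,B^k\in\mathcal B$, not necessarily distinct, with the following property. Put $I_e=\bigcap_iB^i_e$. Then every $B\in\mathcal B$ satisfies $I_e\subseteq B_e$ for all but at most $48|\Gamma|/k$ positions $e\in\Gamma$.*

*Proof.* Identify $D$ with a set of integers, preserving the order. The candidates are the boxes in $\mathcal B$. Each position $e$ supplies two voters, who give $B$ the scores $\min B_e$ and $-\max B_e$.

Take the committee from Lemma 7.1 with $N=2|\Gamma|$, and pad it to a list of $k$ boxes from $\mathcal B$. Padding creates no new defections. If neither voter of $e$ defects to $B$, then
$$\min B_e\le\max_i\min B^i_e\qquad\text{and}\qquad\max B_e\ge\min_i\max B_e^i.$$
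These inequalities give $I_e\subseteq B_e$. ∎

## 8 Evaluating a Threshold Forest

### 8.1 Proof of Theorem 2.1

**Preprocessing.** Let $\mathcal B$ be the family of boxes $B^\ell$ that contain $x$. It is nonempty, since $x$ reaches a leaf in every tree. Apply Lemma 7.3 with $\Gamma=E$, and store the indices of the $k$ chosen leaves. This takes $k\lambda$ bits.

**Answering a query $q$.** Read the redundancy and compute the intervals $I_e$. Walk down $T_q$ from the root, handling each test $x_e\le\theta$ as follows.

- If all values in $I_e$ give the same outcome, follow that outcome.
- Otherwise read $x_e$, unless it has already been read, and follow the true outcome.

Output the label of the leaf $\ell$ where the walk ends.

**Correctness.** Every stored box contains $x$, so $x_e\in I_e$ for all $e$. Hence the walk always follows the true outcome, and $\ell$ is the leaf that $x$ reaches in $T_q$.

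**Bounding the number of reads.** Suppose that $x_e$ is read at the test $x_e\le\theta$. Then $I_e$ contains values giving both outcomes. All values in $B^\ell_e$ give the same outcome, because this test lies on the path to $\ell$. Therefore $I_e\not\subseteq B^\ell_e$. Since $B^\ell\in\mathcal B$, Lemma 7.3 allows at most $48m/k$ such positions. ∎

**Corollary 8.1.** *For every $k\ge1$, a $K$-search algorithm can be simulated with $O(kK)$ words of redundancy and $O(m/k)$ entries read. It can also be simulated with $O(\sqrt{mK})$ words of redundancy and $O(\sqrt{mK})$ probes in total.*

*Proof.* Combine Theorem 2.1 with Fact 6.3. For the second statement, take $k=\lceil\sqrt{m/K}\rceil$ if $K\le m$. If $K>m$, read all of $x$. ∎

### 8.2 Handling Vertex Updates

Now let $E=[n]\times[n]$, so that $m=n^2$. A vertex update at $v$ replaces row $v$ and column $v$. A position *touches* a set $S\subseteq[n]$ if its row or its column is in $S$.

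**Theorem 8.2.** *Fix a $K$-search algorithm with $K\ge n$. After $O(n^2)$ probes of preprocessing, and in $O(n^2)$ words of space, we can support vertex updates and run the algorithm on the current data with either of the following guarantees.*

1. *Updates take $O(n^{3/2})$ amortized probes, and queries take $O(n\sqrt K)$ probes.*
2. *Updates and queries take $O(n^{4/3}K^{1/3})$ probes in the worst case.*

We may assume that $K\le m$, since otherwise a query can afford to read all of $x$.

**Masked boxes.** After an update, a query may reach a leaf whose box did not contain the old data. Such a leaf was not a candidate when the committee was chosen. We therefore enlarge the set of candidates.

For a leaf $\ell$ and a set $S\subseteq[n]$, define the *masked box* $B^{\ell,S}$ by
$$B^{\ell,S}_e=\begin{cases}D&\text{if $e$ touches $S$,}\\ B^\ell_e&\text{otherwise.}\end{cases}$$
By Fact 6.3, the pair $(\ell,S)$ can be named with $3Kw+n$ bits, which is $O(K)$ words.

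**Refreshing a group.** Fix a partition of $E$ into $G$ *groups*, each of size $O(m/G)$. To *refresh* a group $\Gamma$, we read $x$ on $\Gamma$ and restrict all masked boxes to $\Gamma$. We apply Lemma 7.3 to those that contain $x|_\Gamma$, and store the names of the $k$ chosen boxes. This takes $O(m/G+kK)$ probes. Preprocessing refreshes every group.

**Lemma 8.3.** *Suppose that the memory holds a set $S$ of vertices such that, for each group, $S$ contains every vertex updated since that group was last refreshed. Then a query can be answered with $O(GkK+m/k+n|S|)$ probes.*

*Proof.* Read $S$ and all $G$ committees. For each position $e$, compute $I_e$ from the committee of its group. Walk down $T_q$ as in Section 8.1, except that a tested entry touching $S$ is always read. There are at most $2n|S|$ such entries.

Any other entry is unchanged since its group was refreshed, so it lies in $I_e$. Hence the walk ends at the correct leaf $\ell$.

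Fix a group $\Gamma$, and let $x'$ be its contents at its last refresh. The box $B^\ell$ contains $x$, and $x'$ differs from $x|_\Gamma$ only in positions touching $S$. So the restriction of $B^{\ell,S}$ to $\Gamma$ contains $x'$, and it was a candidate at that refresh.

If an entry $e\in\Gamma$ not touching $S$ is read, then $I_e\not\subseteq B^\ell_e=B^{\ell,S}_e$. By Lemma 7.3, this happens for at most $48|\Gamma|/k$ positions. Summing over the groups gives $48m/k$. ∎

*Proof of Theorem 8.2.* Every update first writes its $O(n)$ new entries.

**(1)** Take $G=1$ and $k=\lceil\sqrt{m/K}\rceil$. Refresh after every $\lceil\sqrt n\rceil$ updates, and let $S$ be the set of vertices updated since the last refresh. A refresh costs $O(m)$, so the amortized update cost is $O(n^{3/2})$. By Lemma 8.3, a query costs $O(\sqrt{mK}+n^{3/2})=O(n\sqrt K)$.

**(2)** Take $G=k=\lceil(m/K)^{1/3}\rceil$. Each update ends by refreshing the next group in cyclic order. Let $S$ be the set of vertices in the last $G$ updates. An update costs $O(n+m/G+GK)$, and a query costs $O(G^2K+m/G+nG)$. Both $G^2K$ and $m/G$ are $O(m^{2/3}K^{1/3})$, and $nG=O(n^{4/3})$.

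In both cases the committees occupy $O(GkK)=O(m)$ words, and preprocessing takes $O(m)$ probes. ∎

# Part III. Applications

## 9 Algorithms with Few Searches

It remains to solve each problem with few searches. All queries in this section have $O(n)$ words.

### 9.1 Products and Shortest Paths

**Lemma 9.1.** *The product $M\otimes v$ can be computed with $n$ searches. So can single-source shortest paths in an induced subgraph.*

*Proof.* For row $i$ of the product, apply Fact 6.4 to the positions $(i,j)$ with $v_j<\infty$, using the offsets $v_j$.

For shortest paths, run Dijkstra's algorithm inside the queried set $A$. Let $R\subseteq A$ be the set of settled vertices, with distances $d(\cdot)$. The next step minimizes $d(i)+x_{ij}$ over $i\in R$ and $j\in A\setminus R$. By Fact 6.4 this is one search, and there are at most $n$ steps. ∎

The Boolean product is the special case in which $1$ is encoded as weight $0$, and $0$ as weight $\infty$.

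### 9.2 Optimal Transport

An instance has $N$ rows and columns in total, and costs $x_{ij}\in\{0,\dots,W\}$ with $W\ge1$. The query gives nonnegative integer supplies $a_i$ and demands $b_j$, each summing to $U\ge1$. A *plan* is a nonnegative matrix $f$ with row sums $a$ and column sums $b$. Its cost is $\sum f_{ij}x_{ij}$.

Let $\mathrm{opt}(S)$ be the least cost of a plan supported on a set $S$ of positions, and let $\mathrm{OPT}$ be the least cost overall. By total unimodularity, these values are attained by integer plans whenever they are finite.

**Lemma 9.2.** *An optimal integer plan can be found with $O(N\log(NWU))$ searches.*

We run a cutting-plane method on the dual, as in [BBE+22]. We use Grünbaum's theorem [Grü60]: a closed halfspace containing the centroid of a convex body contains at least a $1/e$ fraction of its volume.

**The algorithm.** Let $S$ be the support of some plan with at most $N$ nonzero entries. The northwest-corner rule finds one from $a$ and $b$ alone. Read the costs in $S$. Put
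$$\delta=\frac1{4U},\qquad H=NW+1,\qquad P=[-H,H]^N.$$
While $\mathrm{vol}(P)\ge\delta^N$, let $(y,z)$ be the centroid of $P$. Use one search to look for a position $(i,j)$ with $x_{ij}<y_i+z_j-\delta$.

- *Constraint cut.* If such a position is found, read $x_{ij}$ and add $(i,j)$ to $S$. Intersect $P$ with $\{(y',z'):y'_i+z'_j\le x_{ij}+\delta\}$.
- *Objective cut.* Otherwise, intersect $P$ with $\{(y',z'):a\cdot y'+b\cdot z'\ge a\cdot y+b\cdot z\}$.

Finally, output a cheapest integer plan supported on $S$.

**Bounding the number of searches.** In both cases, the centroid is outside the interior of the halfspace that we keep. So each round multiplies the volume by at most $1-1/e$. Hence there are $O(N\log(2H/\delta))$ rounds, each with at most two searches.

**Claim 9.3.** *For the final set $S$, there is $(y^*,z^*)\in[-NW,NW]^N$ with $y^*_i+z^*_j\le x_{ij}$ for all $(i,j)\in S$ and $a\cdot y^*+b\cdot z^*=\mathrm{opt}(S)$.*

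*Proof.* Let $f$ be an optimal plan supported on $S$. Form a digraph on the rows and columns. It has an arc $i\to j$ of cost $x_{ij}$ for each $(i,j)\in S$, and an arc $j\to i$ of cost $-x_{ij}$ whenever $f_{ij}>0$. By optimality, it has no negative cycle.

Let $p(v)\in[-NW,0]$ be the least cost of a path ending at $v$, where the empty path is allowed. Then $p(j)-p(i)\le x_{ij}$ on $S$, with equality whenever $f_{ij}>0$. Put $y^*_i=-p(i)$ and $z^*_j=p(j)$. Then
$$a\cdot y^*+b\cdot z^*=\sum f_{ij}(y^*_i+z^*_j)=\mathrm{opt}(S).\qquad∎$$

*Proof of Lemma 9.2.* It remains to show that $\mathrm{opt}(S)=\mathrm{OPT}$. Consider the cube $(y^*,z^*)+[-\delta/2,\delta/2]^N$. It lies in $[-H,H]^N$ and satisfies every constraint cut. Its volume is $\delta^N$, which exceeds the final volume of $P$. So some point of the cube violates an objective cut, made at some centroid $(y,z)$.

Every point of the cube has objective value at least $\mathrm{opt}(S)-\delta U$. Hence
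$$a\cdot y+b\cdot z>\mathrm{opt}(S)-\delta U.$$
The search at $(y,z)$ found nothing, so $y_i+z_j\le x_{ij}+\delta$ for *all* positions. For an optimal plan $f^*$ this gives
$$a\cdot y+b\cdot z=\sum f^*_{ij}(y_i+z_j)\le\mathrm{OPT}+\delta U.$$
Therefore $\mathrm{OPT}\le\mathrm{opt}(S)<\mathrm{OPT}+1/2$. Both numbers are integers, so they are equal. ∎

### 9.3 Matchings

**Lemma 9.4.** *A maximum-weight matching in an induced subgraph of a bipartite graph can be found with $O(n\log(nW))$ searches.*

*Proof.* Absent edges have weight $0$. Let $A_1$ and $A_2$ be the queried vertices on the two sides, and assume that both sets are nonempty. Give these vertices unit supplies and unit demands, respectively. Add a dummy row of supply $|A_2|$ and a dummy column of demand $|A_1|$. A position in $A_1\times A_2$ costs $W-x_{ij}$, and a position in the dummy row or column costs $W$.

The restrictions of integer plans to $A_1\times A_2$ are exactly the matchings. The cost of a plan is $W(|A_1|+|A_2|)$ minus the weight of its matching. A test on a cost either has a known outcome or is a test of the opposite direction on $x_{ij}$. So Lemma 9.2 applies. ∎

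**Lemma 9.5.** *Given a maximum matching of a general graph and a vertex update, a maximum matching of the new graph can be found with $O(n)$ searches.*

*Proof.* Remove the matching edge at the updated vertex, if there is one. This loses at most one edge, and the update raises the optimum by at most one. So at most three runs of Edmonds' augmenting-path procedure [Edm65] suffice.

A run maintains an alternating forest and a set of blossoms. Each step looks for an edge from an outer vertex to a vertex outside the forest, or to an outer vertex in a different blossom. This is one search. If there is no such edge, the matching is maximum. Otherwise, the edge adds two vertices to the forest, contracts a blossom, or completes an augmenting path. Each of the first two events happens at most $n/2$ times in a run. So a run makes at most $n+1$ searches. ∎

### 9.4 Wrapping Up

Theorem 2.2 follows from Corollary 8.1 and Lemmas 9.1, 9.2 and 9.4.

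Theorem 2.3 follows from Theorem 8.2. For item (1) we use Lemma 9.1. For item (2) we keep the matching in $O(n)$ words, and after each update we pass it, with the updated vertex, as a query to the algorithm of Lemma 9.5. For item (3) we run the algorithm of Lemma 9.4 after each update. In the last two cases, the initial matching is computed during preprocessing. ∎

# Part IV. The Lower Bound

## 10 Boolean Vector-Matrix-Vector Queries

In this section we prove Theorem 2.4. The preprocessing and query algorithms may share a random string, and reading the redundancy is free. Throughout, $L=2^{\sqrt{\log n}}$ and $n$ is sufficiently large. We use two known results.

- **Behrend's construction [Beh46].** There is a constant $c_1>0$ such that, for every $h\ge1$, some $A\subseteq[h]$ with $|A|\ge h/2^{c_1\sqrt{\log h}}$ contains no three-term arithmetic progression. That is, $a+a''=2a'$ with $a,a',a''\in A$ forces $a=a'=a''$.
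- **Set disjointness [KS92, Raz92].** Alice and Bob need $\Omega(N)$ bits of communication to decide whether their subsets of $[N]$ intersect, even with public coins and error $1/3$.

**High-level strategy.** Alice hides each element of her set at a random place in its own segment of the matrix, and sends the redundancy to Bob. Bob tests his set with a few queries. He knows the hiding places, so he needs Alice's help only when the query algorithm reads one. The query algorithm does not know them, so this rarely happens.

### 10.1 Segments

Let $b$ be an integer with $1\le b\le n/3$, to be chosen later. Put $h=\lfloor n/(3b)\rfloor\ge n/(6b)$, and let $A\subseteq[h]$ be a Behrend set. We use $3hb$ rows and $3hb$ columns, both indexed by $[3h]\times[b]$. All other entries are zero.

For $(p,a,i)\in[h]\times A\times[b]$, the *segment* $(p,a,i)$ consists of the $b$ entries in row $(p+a,i)$ and columns $(p+2a,j)$, $j\in[b]$. The pair $(p+a,p+2a)$ determines $p$ and $a$, so the segments are disjoint. Their number is
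$$N=h|A|b\ \ge\ \frac{n^2}{36\,b\,L^{c_1}}.\tag{2}$$
Also $n/6\le N\le n^2$.

**Claim 10.1.** *Fix $p\in[h]$ and $Y_p\subseteq A\times[b]$. Take the rows $(p+a,i)$ with $(a,i)\in Y_p$, and the columns $(p+2a',j)$ with $a'\in A$ and $j\in[b]$. This submatrix contains the segments $(p,a,i)$ with $(a,i)\in Y_p$, and meets no other segment.*

*Proof.* The containment is immediate. Suppose that its entry in row $(p+a,i)$ and column $(p+2a',j)$ lies in a segment $(p'',a'',i)$. Then $p+a=p''+a''$ and $p+2a'=p''+2a''$. Subtracting gives $a+a''=2a'$. Hence $a''=a$ and $p''=p$. ∎

### 10.2 The Protocol

Take $\rho=O(\log n)$ independent copies of the data structure, so that their majority answer to a query is wrong with probability at most $1/(100h)$. Put
$$R=\rho r,\qquad T=\rho ht,\qquad Q=R+5T/b+7.$$

Alice has a set $Z$ of segments and Bob has a set $Y$ of segments. The public coins supply the random strings of the copies. Independently, they *mark* one uniformly random entry in each segment.

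1. Alice forms the matrix whose ones are exactly the marked entries of the segments in $Z$. She sends its $R$ bits of redundancy.
2. For each $p\in[h]$, Bob runs the query of Claim 10.1 with $Y_p=\{(a,i):(p,a,i)\in Y\}$ on all copies, and takes the majority. These runs make at most $T$ reads in total.
3. Bob answers a read of an unmarked entry with $0$. When a marked entry is read for the first time, he sends the name of its segment, and Alice says whether that segment is in $Z$. If this is needed more than $Q$ times, the protocol aborts.
4. Bob declares that $Y$ and $Z$ intersect if some query returns $1$.

By Claim 10.1, the sets intersect exactly when some query has true answer $1$.

**Claim 10.2.** *The protocol aborts with probability at most $1/128$.*

*Proof.* Fix $Y$, $Z$ and the random strings of the copies. Alice's message depends on the marks, so we take a union bound over its possible values.

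Fix $\alpha\in\{0,1\}^R$, and let Bob run with $\alpha$ as the redundancy. In this run, cut off each query of each copy after $t$ reads, and never abort. The run is deterministic. It depends on the marks only through whether the entries it reads are marked. We ignore repeated reads of an entry.

Call a read *late* if at least $b/2$ entries of its segment have been read before, and *early* otherwise. At most $2T/b$ segments receive a late read. Each segment has one mark, so late reads find at most $2T/b$ marks.

Conditioned on the history, a mark that has not been found is uniform among the unread entries of its segment. So an early read finds a mark with conditional probability at most $2/b$. Let $X$ be the number of marks found by early reads. Then
$$\mathbb E\big[2^X\big]\le(1+2/b)^T\le2^{3T/b}.$$
By Markov's inequality, $\Pr[X\ge R+3T/b+7]\le2^{-R-7}$. Thus, with probability at least $1-2^{-7}$, fewer than $Q$ marks are found for every $\alpha$ simultaneously. This includes Alice's actual message. ∎

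**Lemma 10.3.** *Let $c=c_1+1$. For every integer $b$ with $1\le b\le n/3$,*
$$r+\frac{ht}{b}\ \ge\ \frac{n^2}{b\,L^{c}}.$$

*Proof.* The protocol errs with probability at most $1/100+1/128<1/3$. It communicates
$$R+O(Q\log N)=O\big((r+ht/b)\log^2n\big)$$
bits, and this must be $\Omega(N)$. Now apply (2). The constant factors and the factor $\log^2n$ are together smaller than $L$. ∎

### 10.3 Proof of Theorem 2.4

Let $C=2c+1$ and $b=\lfloor n^2/(2rL^c)\rfloor$. Since $r\ge n$, we have $b\le n/3$. Since $r\le n^2/L^C$, we have $b\ge1$, and therefore $b\ge n^2/(4rL^c)$.

By the choice of $b$, the term $r$ is at most half of the right-hand side in Lemma 10.3. Hence $ht\ge n^2/(2L^c)$. Using $h\le n/(3b)$, we get
$$t\ \ge\ \frac{3nb}{2L^c}\ \ge\ \frac{3n^3}{8rL^{2c}}\ \ge\ \frac{n^3}{rL^C}.\qquad∎$$

**Corollary 10.4.** *For a sufficiently large constant $C$, the bound of Theorem 2.4 holds for each problem in the table of Section 2.2. In particular, for polynomially bounded weights, Theorem 2.2 is optimal among systematic structures up to a factor $n^{o(1)}$, throughout this range of $r$.*

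*Proof.* We encode $u^\top Mv$ in an instance of dimension $O(n)$, in which each entry is a constant or is determined by one entry of $M$. We view $u$ and $v$ as sets, which we may assume to be nonempty.

- *Products.* The Boolean product $Mv$ is a special case of the $(\min,+)$ product, and it determines $u^\top Mv$.
- *Shortest paths.* Use an arc from row $i$ to column $j$ whenever $M_{ij}=1$. Add a source with arcs to all rows, and a sink with arcs from all columns. The answer is $1$ exactly when the sink is reachable in the subgraph induced by $u$, $v$, the source and the sink.
- *Optimal transport.* Use the costs $1-M_{ij}$. Give supply $|v|$ to each row in $u$ and demand $|u|$ to each column in $v$. If the answer is $0$, every plan costs $|u||v|$. Otherwise, the plan that sends one unit across each position of $u\times v$ costs less.
- *Matching.* With weights $M_{ij}$, the answer is $1$ exactly when the subgraph induced by $u$ and $v$ has a matching of positive weight.

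The constant-factor change in dimension is absorbed by increasing $C$. ∎
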